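# Blocking Flows with Arbitrary Capacities in Polylogarithmic Span

Claude

*Autonomous unpublished manuscript*

## Abstract

Blocking flows are a basic building block of network flow algorithms. Since the 1980s, the best parallel algorithms for finding one in an acyclic network with arbitrary capacities have had $\tilde O(n)$ span. Polylogarithmic span was known only for shallow networks or small capacities.

We show that the general problem is in NC. For any directed graph with nonnegative real capacities, our algorithm finds a circulation that exactly saturates an edge of every directed cycle. It is deterministic, and it uses polynomial work and polylogarithmic span, both independent of the capacities. A randomized version has $O(\log^5 m)$ span. The algorithm solves the small and the large capacity scales independently and repairs the combined solution at a single scale. The repair uses bipartite matching and a new procedure that turns approximate saturation into exact saturation. As applications, we remove all cycles from a flow in NC, and we find minimum-cost circulations with real capacities and integer costs of magnitude at most $C$ in $\tilde O(n\log(nC))$ span.

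## 1 Introduction

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges, capacities $c:E\to\mathbb R_{\ge0}$, a source $s$ and a sink $t$. A flow is *blocking* if every $s$–$t$ path in $G$ contains a saturated edge. Dinitz [7] introduced blocking flows to compute maximum flows, and they have been a standard subroutine since. Sequentially, a blocking flow in an acyclic network takes $O(m\log n)$ time [24].

The parallel problem is much less understood. Shiloach and Vishkin [23] obtained $O(n\log n)$ span for layered networks in 1982. Goldberg and Tarjan [11] and Vishkin [25] obtained the same span for all acyclic networks. A 2026 paper of Karczmarz and Pilarski [16] still quotes $\tilde O(n)$, and we know of no sublinear bound for general capacities.

Two special cases admit polylogarithmic span. The first is networks of small depth [4, 5]. The second is polynomially bounded integer capacities, where even maximum flow reduces to bipartite matching [17]. With large capacities, however, maximum flow is P-complete [13], and so is the lexicographically first blocking flow [4]. This leaves open whether *some* blocking flow can be found quickly in parallel. We answer this question affirmatively (Table 1).

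| Algorithm | Network | Capacities | Span |
|---|---|---|---|
| Shiloach–Vishkin [23] | layered | arbitrary | $O(n\log n)$ |
| Goldberg–Tarjan [11], Vishkin [25] | acyclic | arbitrary | $O(n\log n)$ |
| Cheriyan–Maheshwari [4] | three layers | arbitrary | polylog (R) |
| Scaling and matching [3, 8, 17] | any | integers $\le U$ | $\log U\cdot\mathrm{polylog}\,m$ |
| **This paper** | any | arbitrary | $\mathrm{polylog}\,m$, or $O(\log^5m)$ (R) |

**Table 1: Span bounds for blocking flows.** All algorithms have polynomial work. (R) marks a randomized bound.

**Our approach.** The natural strategy is to process the capacities from large to small. The obstacle is cancellation. Suppose a long path has capacities $U+\varepsilon_1,U+\varepsilon_2,\dots$ for a huge $U$. Saturating it removes one edge and leaves arbitrary tiny residual capacities on the others. The residual network can have the same form again, so the scales appear one at a time.

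We avoid this chain with two ideas.

The first is a recursion whose halves do not wait for each other. We split the capacities at their median $\theta$. On every large edge we reserve $\mathrm{poly}(m)\cdot\theta$ units, which is enough for all the flow the lower half can produce. The two halves then run independently. The reservation spoils the saturations of the upper half, but only by $\mathrm{poly}(m)\cdot\theta$ each. So however many scales the upper half contains, all remaining errors lie at one scale.

The second is a way to finish one scale exactly. Matching can make a slack very small, but in general not zero. To close the gap, we push small amounts of flow around *undirected* cycles. A push can create new small slacks, so the number of nearly saturated edges does not measure progress. We instead track a difference of two cycle ranks, at a threshold that halves in every round. This quantity reaches zero in $O(\log^2m)$ rounds.

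**Our contributions.** We solve a more general problem. Call a feasible circulation *blocking* if it saturates an edge of every directed cycle. Our results are as follows.

- An algorithm for blocking circulations and blocking flows with arbitrary capacities, with polynomial work and polylogarithmic span (Theorem 3.3).
- A procedure, Snap, that converts near-saturation into saturation while moving little flow and preserving saturated edges (Lemma 3.2).
- Applications to removing flow cycles and to minimum-cost circulations (Corollaries 5.3 and 5.4).

## 2 Preliminaries

**Computational Model.** We use the PRAM, where *work* is the total number of operations and *span* is the number of parallel steps. Real numbers can be added, subtracted, compared and halved at unit cost. Section 5.2 treats capacities written in binary.

We use the following deterministic primitives, each with polynomial work and $O(\log^2m)$ span on inputs of size $m^{O(1)}$ [14, 18]: sorting, list ranking, maximum spanning forests, bridges, all-pairs unweighted shortest paths, and maximal independent sets.

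**Bipartite Matching.** Let $S\ge\log^2m$ bound the span needed to find a perfect matching in a bipartite graph of size $m^{O(1)}$, or to report that none exists, with polynomial work. Chatterjee, Ghosh, Gurjar, Raj and Thierauf [3] proved that this search problem is in NC, so $S=\mathrm{polylog}\,m$ deterministically. Mulmuley, Vazirani and Vazirani [20] achieve $S=O(\log^2m)$ with high probability.

**Graph Notations.** Parallel edges are allowed. We delete edges of capacity zero, and we saturate and delete self-loops.

A *cycle* is a simple directed cycle. A *tour* is a nonempty closed walk that repeats no edge and may traverse edges in either direction. The *nullity* $\mathrm{nul}(X)$ of an edge set $X$ is the number of its edges outside a spanning forest of $X$. Deleting an edge lowers the nullity by one if the edge lies on a tour, and leaves it unchanged otherwise.

A *circulation* is a vector $f\in\mathbb R^E$ that is conserved at every vertex. Its entries may be negative. It is *feasible* if $0\le f\le c$. The *slack* of $e$ is $c_e-f_e$, and $e$ is *saturated* if its slack is zero. A cycle is *blocked* if it has a saturated edge. *Pushing* $\delta$ along a tour adds $\delta$ on the edges traversed forward and subtracts $\delta$ on the others.

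**Others.** We write $\|f\|=\max_e|f_e|$, and $\tilde O$ hides factors polylogarithmic in $m$. We round $m$ up to a power of two, at least $2$, and keep it fixed in recursive calls. We use the parameters
$$\lambda=\log_2(2m),\qquad L=4\lambda+2,\qquad J=8L\lambda,\qquad M=4m\lambda .$$

## 3 The Algorithm

### 3.1 Two Primitives

The algorithm uses two primitives, which we implement in Section 4. Both take an edge set $H$ with slacks $r\ge0$ and return a circulation supported on $H$. The first makes small slacks much smaller.

**Lemma 3.1 (Shrink).** *For $0<\tau\le\sigma$, $\mathrm{Shrink}(H,r,\sigma,\tau)$ returns a circulation $g$ such that:*

1. *$0\le g\le r$ and $\|g\|\le2m\sigma$;*
2. *every cycle of $H$ that has an edge with $r_e\le\sigma$ has an edge with $r_e-g_e\le\tau$.*

*It runs $\lceil\log_2(\sigma/\tau)\rceil$ phases, each with polynomial work and $O(S)$ span.*

The second turns a sufficiently small slack on a cycle into a saturated edge on that cycle. It may decrease the flow on some edges.

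**Lemma 3.2 (Snap).** *For $\beta>0$, $\mathrm{Snap}(H,r,\beta)$ returns a circulation $h$ such that:*

1. *$h\le r$, $\|h\|\le\beta$, and $h_e=0$ whenever $r_e=0$;*
2. *every cycle of $H$ that has an edge with $r_e\le\beta/4^J$ has an edge with $h_e=r_e$.*

*It is deterministic and has polynomial work and $O(\log^4m)$ span.*

### 3.2 The Recursion on Capacities

Algorithm 1 takes positive capacities and a threshold $b$. An edge is *low* if its capacity is at most $b$. The algorithm blocks every cycle that contains a low edge, using at most $Mb$ units of flow per edge. The initial call sets $b=\max_ec_e$.

---
**Algorithm 1:** $\mathrm{Block}(E,c,b)$

1. Let $k$ be the number of low edges. If $k=0$, return $0$.
2. Let $\theta$ be the $\lceil k/2\rceil$-th smallest capacity. Set $\beta=\theta/(4m)$, $\rho=M\theta$ and $\sigma=\min(\rho,b)$.
3. Let $H$ be the set of edges that lie on a cycle whose capacities all exceed $\theta/2$. Choose one such cycle $C_e$ through each $e\in H$, and set $f^0=\beta\sum_{e\in H}\mathbf 1_{C_e}$.
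4. **In parallel**, compute
   - $f^1\leftarrow\mathrm{Block}(E,\ c-f^0,\ \theta/2)$ (the lower call),
   - $f^2\leftarrow\mathrm{Block}(\{e:c_e>\rho\},\ c-\rho,\ b-\rho)$ (the upper call).
5. $f\leftarrow f^0+f^1+f^2$.
6. $g\leftarrow\mathrm{Shrink}(H,\ c-f,\ \sigma,\ \beta/4^J)$.
7. $h\leftarrow\mathrm{Snap}(H,\ c-f-g,\ \beta)$.
8. Return $f+g+h$.
---

Vectors on a subset of $E$ are extended by zero. The cycles $C_e$ lie in $H$, and there are at most $m$ of them. Hence
$$\beta\le f^0_e\le\theta/4\ \text{ for }e\in H,\qquad f^0_e=0\ \text{ for }e\notin H. \tag{1}$$
In particular, both recursive calls receive positive capacities. The circulation $f^0$ is a cushion that lets Snap decrease flows without making them negative. The amount $\rho$ is the reservation that the upper call leaves for $f^0+f^1$.

**Theorem 3.3 (Main theorem).** *In any directed graph with $m$ edges and nonnegative real capacities, a blocking circulation can be computed with $m^{O(1)}$ work and $O(S\log^3m)$ span. The same holds for a blocking $s$–$t$ flow. In particular, the span is $\mathrm{polylog}\,m$ deterministically and $O(\log^5m)$ with high probability.*

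*For integer capacities written in binary, the output can be made integral, and both problems are in NC.*

We prove the theorem in Section 5.

## 4 Implementing the Primitives

### 4.1 Shrink

Shrink applies capacity scaling [8], and each phase solves a small minimum-cost circulation problem. The reduction of such problems to unweighted matching is standard. We include it for completeness. Its second step is a form of the unfolded graph of Kao, Lam, Sung and Ting [15].

**Lemma 4.1.** *If all capacities and costs are integers of magnitude $m^{O(1)}$, then a minimum-cost integral circulation can be found with polynomial work and $O(S)$ span.*

*Proof.* Replace each edge by parallel copies of unit capacity. Create a left vertex $x^-$ and a right vertex $x^+$ for each copy $x$. Join $x^-$ to $x^+$ at cost $0$. Also join $x^-$ to $y^+$, at the cost of $x$, whenever $y$ leaves the head of $x$.

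A perfect matching is a permutation of the copies, and its non-fixed points form a circulation of the same cost. Conversely, every integral feasible circulation arises in this way, by pairing incoming and outgoing copies at each vertex. So we need a minimum-cost perfect matching. Subtract the costs from a sufficiently large polynomially bounded integer. This gives weights $w\in[1,W]$, with $W=m^{O(1)}$, for which every maximum-weight matching is perfect.

By Egerváry's theorem, the maximum weight equals the minimum of $\sum_up_u$ over all *covers*. These are the integer vectors $p$ with entries in $[0,W]$ that satisfy $p_u+p_v\ge w_{uv}$ on every edge. Given a minimum cover, the edges with equality contain a perfect matching, and any such matching is optimal.

To find a minimum cover, make copies $u_1,\dots,u_W$ of each vertex $u$. For each edge $uv$, join $u_i$ to $v_j$ whenever $i+j\le w_{uv}+1$. A cover $p$ gives the vertex cover $\{u_i:i\le p_u\}$ of this new graph. Conversely, given a vertex cover, let $p_u$ be the number of copies of $u$ in it. If $p_u+p_v<w_{uv}$, then it misses some $u_i$ with $i\le p_u+1$ and some $v_j$ with $j\le p_v+1$. These are adjacent, a contradiction. Thus a minimum vertex cover gives a minimum cover.

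Finally, a minimum vertex cover is obtained from a maximum matching by one reachability computation (König's theorem). A maximum matching is obtained from perfect matching by adding $j$ universal vertices to each side, for all $j$ in parallel. ∎

*Proof of Lemma 3.1.* The phases use thresholds $x=\sigma,\sigma/2,\sigma/4,\dots$ Consider one phase. Let $r$ be the current slacks and let $A=\{e\in H:r_e\le x\}$. Give each edge the integer capacity
$$u_e=\min\{\lfloor2r_e/x\rfloor,\ 2m+1\},$$
which we compute by comparing $r_e$ with multiples of $x/2$. Give cost $-m$ to the edges of $A$ and cost $1$ to the others. Find a minimum-cost integral circulation $z$ by Lemma 4.1. Add $(x/2)z$ to $g$ and subtract it from the slacks, which remain nonnegative.

A cycle has negative cost if it meets $A$, and positive cost otherwise. Decompose $z$ into unit cycles. By optimality, each of them meets $A$. Since $u_e\le2$ on $A$, there are at most $2m$ of them, so $\|z\|\le2m$.

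Again by optimality, every cycle that meets $A$ has an edge with $z_e=u_e$. This edge has $u_e\le2m$, so $u_e=\lfloor2r_e/x\rfloor$, and its new slack is less than $x/2$.

Hence a cycle with a slack of at most $x$ before the phase has a slack of at most $x/2$ after it. This gives the second property. The phase adds at most $mx$ to any edge, and summing over the phases gives $\|g\|\le2m\sigma$. ∎

### 4.2 Snap

Snap pushes flow along many edge-disjoint tours at once. The existence of many such tours goes back to Erdős and Pósa [9]. We need a parallel construction.

**Lemma 4.2 (Tour packing).** *In a set of at most $m$ edges with nullity $\nu$, we can find at least $\nu/(4L)$ edge-disjoint tours deterministically, with polynomial work and $O(\log^2m)$ span.*

*Proof.* Ignore directions. Replace each vertex of degree $d$ by a path of $d$ vertices, each of which takes one incident edge. The new graph has at most $2m$ vertices, maximum degree at most $3$, and nullity $\nu$. Edge-disjoint undirected cycles in it contract to edge-disjoint tours of the input.

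Delete all bridges, which preserves the nullity, and discard isolated vertices. Output each component that is a single undirected cycle. Such a component has nullity one. In the other components, suppress the vertices of degree two. If anything remains, it is a cubic multigraph $K$ with $N\le2m$ vertices. It has $3N/2$ edges and at most $N/2$ components, so its nullity is at most $N$. It therefore suffices to find $N/(4L)$ edge-disjoint undirected cycles in $K$.

There are at most $3N\cdot2^L=m^{O(1)}$ non-backtracking walks of length at most $L$ in $K$. So we can list all its undirected cycles of length at most $L$. A maximal independent set in their conflict graph gives a maximal edge-disjoint family, say of size $q$.

Suppose $qL\le N/4$. Removing the family leaves at least $5N/4$ edges, so the average degree is at least $5/2$. By the Moore bound [1], a graph with $N$ vertices, average degree $d\ge2$ and girth $\gamma$ satisfies $N\ge(d-1)^{\lfloor(\gamma-1)/2\rfloor}$. (Loops and parallel edges give $\gamma\le2$, where this is trivial.) The remaining graph therefore has girth at most $2\log_{3/2}N+2\le L$. This contradicts maximality, so $q>N/(4L)$. ∎

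We now describe Snap. For the current slacks $r$, define
$$H_x=\{e\in H:r_e>x\},\qquad \nu(x)=\mathrm{nul}(H_0)-\mathrm{nul}(H_x).$$
Let $F$ be a spanning forest of $H_0$ of maximum total slack. Then $F\cap H_x$ is a spanning forest of $H_x$ for every $x\ge0$. Hence $\nu(x)$ is the number of edges of $H_0\setminus F$ with slack at most $x$.

---
**Algorithm 2:** $\mathrm{Snap}(H,r,\beta)$

1. Set $h\leftarrow0$ and $x\leftarrow\beta$.
2. Repeat the following round $J$ times.
   - Compute $F$, and let $R=\{e\in H_0\setminus F:r_e\le x/2\}$.
   - If $|R|>\nu(x)/2$, find edge-disjoint tours in $F\cup R$ by Lemma 4.2. For each tour **in parallel**, let $\delta$ be its minimum slack, and orient the tour so that an edge of slack $\delta$ is traversed forward. Push $\delta$ along it, updating $h$ and $r$.
   - Set $x\leftarrow x/2$.
3. Return $h$.
---

**Lemma 4.3 (One round).** *Consider a round that starts with threshold $x$, and use primes for values at its end.*

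1. *For every edge, $0\le r'_e\le2r_e$ and $|r'_e-r_e|\le x/2$.*
2. *$\nu'(x/2)\le\bigl(1-\frac1{8L}\bigr)\nu(x)$.*

*Proof.* If $|R|\le\nu(x)/2$, then the slacks do not change, and $\nu'(x/2)=|R|\le\nu(x)/2$. Both claims follow.

Suppose $|R|>\nu(x)/2$. Since $F$ is a forest, every tour contains an edge of $R$, so it has $\delta\le x/2$. Also $\delta\le r_e$ for every edge $e$ of the tour. Each edge lies on at most one tour, which proves the first claim.

The set $F\cup R$ has nullity $|R|$, so the round uses $q\ge|R|/(4L)\ge\nu(x)/(8L)$ tours. At least one edge of each tour leaves $H_0$, and no edge enters $H_0$. Delete one such edge from each tour in turn. The tours are edge-disjoint, so each edge still lies on a tour when it is deleted. Further deletions cannot raise the nullity. Therefore
$$\mathrm{nul}(H'_0)\le\mathrm{nul}(H_0)-q.$$
No slack drops by more than $x/2$, so $H_x\subseteq H'_{x/2}$, and
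$$\mathrm{nul}(H'_{x/2})\ge\mathrm{nul}(H_x).$$
Subtracting gives $\nu'(x/2)\le\nu(x)-q$, which proves the second claim. ∎

*Proof of Lemma 3.2.* The vector $h$ is a sum of pushes along tours, so it is a circulation. By Lemma 4.3(1), slacks stay nonnegative and edges of slack zero never change. Moreover, $\|h\|\le\beta/2+\beta/4+\dots\le\beta$. This gives the first property.

The final threshold is $x=\beta/2^J$. Initially $\nu(\beta)\le m$, so by Lemma 4.3(2) we end with
$$\nu(x)\le m\,e^{-J/(8L)}=m\,e^{-\lambda}<1 .$$
Thus $\mathrm{nul}(H_0)=\mathrm{nul}(H_x)$, which means that no edge of $H_0\setminus H_x$ lies on a tour of $H_0$.

Now take a cycle with an edge $e$ whose initial slack is at most $\beta/4^J$. Slacks at most double in a round, so the final slack of $e$ is at most $\beta/2^J=x$. If all edges of the cycle had positive final slack, the cycle would be a tour of $H_0$ through an edge of $H_0\setminus H_x$. So one of its edges has final slack zero.

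There are $J=O(\log^2m)$ rounds, each with polynomial work and $O(\log^2m)$ span. ∎

## 5 Analysis

### 5.1 Correctness

We first show that the recursion is balanced.

**Lemma 5.1 (Halving).** *If a call of Algorithm 1 has $k\ge1$ low edges, then each of its recursive calls has at most $\lfloor k/2\rfloor$ low edges.*

*Proof.* A low edge of the lower call has $c_e-f^0_e\le\theta/2$. By (1), it has $c_e\le3\theta/4<\theta$. At most $\lceil k/2\rceil-1$ edges have this property. A low edge of the upper call has $\theta\le\rho<c_e\le b$. At most $k-\lceil k/2\rceil$ edges have this property. ∎

**Lemma 5.2 (Invariant).** *Suppose $1\le k<2^d$ for an integer $d\le\lambda$. Then $\mathrm{Block}(E,c,b)$ returns a feasible circulation that blocks every cycle containing a low edge and has norm at most $4md\,b$.*

*Proof.* We use induction on $d$. Put $M'=4m(d-1)\le M$. By Lemma 5.1, each recursive call either has no low edge and returns $0$, or satisfies the induction hypothesis. In both cases its output is feasible for its own capacities and blocks the cycles through its own low edges. Also,
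$$\|f^1\|\le M'\theta/2,\qquad\|f^2\|\le M'\max(b-\rho,0). \tag{2}$$
We will use that $\theta\le b$ and $\theta\le\rho$, so that $\theta\le\sigma$.

*Feasibility.* The lower call guarantees $f^0+f^1\le c$. By (1) and (2), we also have $f^0+f^1\le\theta/4+M\theta/2\le\rho$. If $c_e\le\rho$ then $f^2_e=0$, and if $c_e>\rho$ then $f^2_e\le c_e-\rho$. In both cases $0\le f_e\le c_e$.

Lemmas 3.1 and 3.2 then give $f+g+h\le c$. On $H$ we have $f+g+h\ge f^0-\beta\ge0$, and outside $H$ both $g$ and $h$ vanish. So the output is feasible. The two lemmas also show that an edge saturated by $f$ stays saturated.

*Blocking.* Let $Q$ be a cycle that contains a low edge.

Suppose first that $Q$ has an edge with $c_e-f^0_e\le\theta/2$. The lower call blocks $Q$, so $f^0+f^1$ equals $c$ on some edge of $Q$. Since $f^2\ge0$ and $f\le c$, this edge is saturated by $f$, and hence by the output.

Otherwise all capacities on $Q$ exceed $\theta/2$, so $Q\subseteq H$. We claim that $Q$ has an edge with $c_e-f_e\le\sigma$. There are three cases.

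- If $b\le\rho$, the low edge of $Q$ has slack at most $b=\sigma$.
- If $b>\rho$ and $Q$ has an edge of capacity at most $\rho$, that edge has slack at most $\rho=\sigma$.
- In the remaining case, $b>\rho$ and $Q$ is a cycle of the upper call that contains one of its low edges. So some edge of $Q$ has $f^2_e=c_e-\rho$, and its slack is at most $\rho=\sigma$.

By Lemma 3.1, $Q$ has an edge of slack at most $\beta/4^J$ after Line 6. By Lemma 3.2, it has a saturated edge after Line 7.

*Norm.* From $\theta\le b$ and $\theta\le\rho$ we get $\theta/2+\max(b-\rho,0)\le b$. So (2) gives $\|f^1\|+\|f^2\|\le M'b$. The other terms satisfy $\|f^0\|\le b/4$, $\|g\|\le2mb$ and $\|h\|\le b/4$. The total is at most $(M'+4m)b=4md\,b$. ∎

### 5.2 Cost Bounds

*Proof of Theorem 3.3.* In the initial call every edge is low, and $k\le m<2^\lambda$. By Lemma 5.2, the output is a blocking circulation.

For a blocking flow, add an edge $(t,s)$ of capacity $2\sum_ec_e$. By conservation at $t$, this edge is never saturated. It closes every simple $s$–$t$ path into a cycle. So a blocking circulation of the new graph restricts to a blocking flow of $G$.

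*Work and span.* By Lemma 5.1, the calls with $k\ge1$ form a binary tree with at most $\lambda$ levels and fewer than $2m$ nodes. In each call, Lines 1–3 use sorting and all-pairs unweighted shortest paths. Multiplying a real number by a polynomially bounded integer takes $O(\log m)$ additions. In Line 6 we have
$$\frac{\sigma}{\beta/4^J}\le4mM\cdot4^J,$$
so Shrink runs $O(\log^2m)$ phases. Apart from its recursive calls, a call therefore takes polynomial work and $O(S\log^2m+\log^4m)=O(S\log^2m)$ span. The two recursive calls run in parallel, so the total span is $O(S\log^3m)$.

The algorithm is deterministic except possibly for matching. It solves polynomially many matching instances, so with the randomized algorithm all answers are correct with high probability.

*Binary capacities.* Suppose the capacities are $B$-bit integers. Each level of recursion adds $O(\log m)$ fractional bits to the arguments of the calls. Within a call, the thresholds of Shrink and Snap have $O(\log^2m)$ more fractional bits than these arguments. The amounts pushed by Snap are existing slacks and need no new bits. All magnitudes are at most $2^Bm^{O(1)}$. So every capacity, flow and threshold has $B+O(\log^2m)$ bits, and each operation on them is in NC.

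*Integrality.* We round the output bit by bit, as in Cohen [5]. Suppose all values are multiples of $2^{-j}$, where $j\ge1$. By conservation, the edges whose values are odd multiples of $2^{-j}$ have even degree at every vertex. Pair these edges at each vertex to partition them into tours, and push $2^{-j}$ along each tour. All values become multiples of $2^{-(j-1)}$.

Feasibility is preserved because the bounds $0$ and $c_e$ are integers. Edges with integer values do not change, so saturated edges stay saturated. There are $O(\log^2m)$ such steps, each with $O(\log^2m)$ span. ∎

### 5.3 Applications

Sleator and Tarjan [24] showed how to remove all cycles from a flow in $O(m\log n)$ sequential time. Theorem 3.3 gives a parallel counterpart.

**Corollary 5.3 (Acyclic flows).** *Given any $f\in\mathbb R^E_{\ge0}$, we can find $f'$ with $0\le f'\le f$ that has the same net outflow at every vertex and has acyclic support. This takes polynomial work and $O(S\log^3m)$ span.*

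*Proof.* Use $f$ as the capacities, and subtract a blocking circulation from $f$. ∎

The second application uses the cancel-and-tighten algorithm of Goldberg and Tarjan [12], whose cancel step computes a blocking circulation. We recall their argument.

**Corollary 5.4 (Minimum-cost circulations).** *For real capacities and integer costs of magnitude at most $C\ge1$, a minimum-cost circulation can be found deterministically with $m^{O(1)}\log(nC)$ work and $\tilde O(n\log(nC))$ span.*

*Proof.* Maintain a feasible circulation and vertex prices $p$. The reduced cost of a residual edge $(u,v)$ is its cost plus $p(u)-p(v)$. We keep all reduced costs at least $-\varepsilon$, starting from the zero circulation, $p=0$ and $\varepsilon=C$. Call a residual edge *admissible* if its reduced cost is negative. Let $N$ be the power of two with $n\le N<2n$.

In each iteration, add a blocking circulation of the admissible graph, with respect to the residual capacities. New residual edges have positive reduced cost, so the admissible graph becomes acyclic. Let $\ell(v)\in[1,n]$ be the number of vertices that reach $v$ in this graph. Decrease each $p(v)$ by $\ell(v)\varepsilon/N$.

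The reduced cost of an admissible edge rises by at least $\varepsilon/N$. That of any other residual edge was nonnegative and falls by at most $(n-1)\varepsilon/N$. So we may replace $\varepsilon$ by $(1-1/N)\varepsilon$.

After $O(n\log(nC))$ iterations we have $\varepsilon<1/n$. Every residual cycle then has an integer cost greater than $-1$, so the circulation is optimal. ∎

### 5.4 Comparisons and Discussions

Theorem 3.3 lowers the span of blocking flows from $\tilde O(n)$ to polylogarithmic, and it does not need the network to be acyclic. Corollary 5.4 improves the $O(n^2\log n\log(nC))$ span of [11] by a factor of $n$, up to polylogarithmic terms. Orlin's algorithm [21] has $\tilde O(m)$ span for arbitrary costs, so the corollary is stronger when $m$ is much larger than $n\log(nC)$.

Our gain is in span only. The work is a polynomial of high degree, compared with $\tilde O(n^2)$ in [23, 25]. We have not tried to optimize Lemmas 4.1 and 4.2. A further source of overhead is that every lower call keeps all the large edges. Whether near-linear work and sublinear span can be achieved together for arbitrary capacities is not settled here.

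## 6 Related Work on Parallel Flows

**Restricted and approximate problems.** Goldberg, Plotkin and Vaidya [10] gave sublinear-span algorithms for maximal sets of disjoint paths and for flows in zero-one networks. Cohen [5] used path counts to compute blocking flows in networks of small depth. Serna and Spirakis [22] approximated maximum flows with large capacities in RNC. An approximation does not in general saturate an edge on every path, which is the gap that Snap closes.

**Strongly polynomial algorithms.** Treating edges far above the current scale as uncapacitated is a familiar idea, used by Orlin [21] and by Dadush, Orlin, Sidford and Végh [6], among others. Those algorithms solve harder problems and visit the scales in sequence. Karczmarz and Pilarski [16] recently improved the tradeoff between work and span for strongly polynomial maximum flow.

**Pushing along many cycles.** Moving a fractional solution along many edge-disjoint cycles at once was used for planar matching by Mahajan and Varadarajan [19] and by Anari and Vazirani [2]. Snap uses the same basic step. Its halving threshold and its potential $\nu$ ensure that all nearly blocked cycles become blocked while the total movement stays small.
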